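\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathfrak H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\Or}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
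\newcommand{\fq}{\mathfrak q}
\newcommand{\fN}{\mathfrak N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cl}{\mathrm{Cl}}

\begin{document}

\title[Non-vanishing of Heegner cycles at most split primes]{Primitives of modular forms and the non-vanishing of Heegner cycles at most split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F33, 11F67, 11G40; Secondary 11G15, 11J91, 14C25}

\begin{abstract}
Fix a newform of even weight at least four and a ring class character of sufficiently large $\ell$-power conductor. We prove that the $p$-adic period of the associated Heegner cycle is a unit for all split primes $p$ outside a set of arbitrarily small upper density. The proof compares the transcendental primitives of cusp forms in characteristic zero with their algebraic primitives in characteristic $p$. It follows that the Selmer group of this fixed motive has dimension one, and is spanned by an algebraic cycle, for a positive proportion of all primes.
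\end{abstract}

\maketitle

\section{Introduction}

Let $f=\sum a_rq^r$ be a cusp form of weight $k=2\kappa$, and let $\D=q\,d/dq$. Brown and Hain \cite{BH} describe the algebraic de~Rham cohomology of the modular curve of level one as the cokernel of $\D^{k-1}$ on weakly holomorphic modular forms. Its periods are integrals of $f$ against polynomials of degree at most $k-2$. The class of $f$ is non-zero, so these integrals are transcendental functions of their endpoints. They have $p$-adic counterparts, which are the values of the series
\begin{equation}\label{eqn:G}
G_f=\sum_{p\nmid r}\frac{a_r}{r^{\kappa}}\,q^r
\end{equation}
and of the other primitives of $f$. By a theorem of Bertolini, Darmon and Prasanna \cite{BDP}, the values of $G_f$ at CM points compute the $p$-adic Abel--Jacobi images of Heegner cycles.

A non-trivial motivic class ought to have non-zero periods at every place. In this paper we prove a statement of this kind for Heegner cycles, in which the cycle is fixed and the prime $p$ varies.

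The case of an elliptic curve $E$ shows what is at stake. If a Heegner point has infinite order, then by the Mordell--Weil theorem its Kummer class is non-zero for every $p$. Kolyvagin's method then determines the $p$-adic Selmer groups of $E$ for all $p$ at once. For $k\ge4$ the point becomes a cycle on a Kuga--Sato variety, and Kolyvagin's method still applies at each prime where the Abel--Jacobi class is non-zero \cite{Nekovar,CH}. However, no Mordell--Weil theorem is known for these cycles. Knowing that the height is non-zero, or that the class is non-zero at one prime, gives no information about any other prime.

\subsection{Statement of the theorem}\label{sect:statement}
Fix an embedding $\Qb\subset\C$. Let $f$ be a normalized newform of weight $k=2\kappa\ge4$ on $\Gamma_0(N)$, with coefficient field $K_f$. Let $K$ be an imaginary quadratic field of odd discriminant $-D_K<-3$ in which every prime factor of $N$ splits. Choose an ideal $\fN$ with $\Or_K/\fN\cong\Z/N\Z$. Let $\ell\nmid 2ND_K$ be a prime, and set
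$$
\Or_n=\Z+\ell^n\Or_K,\qquad \Cl_n=\mathrm{Pic}(\Or_n).
$$
The Heegner points $x_\fa=(\C/\fa,\ \fN^{-1}\fa/\fa)$ of $Y_0(N)$, for $\fa\in\Cl_n$, form one Galois orbit over $K$. A character of $\Cl_n$ has conductor $\ell^n$ if it does not factor through $\Cl_{n-1}$.

Let $p\nmid 6N\ell$ be a prime which splits in $K$, and let $v$ be a place of $\Qb$ above $p$. The series (\ref{eqn:G}) defines a $p$-adic modular function $G_{f,v}$, which can be evaluated at the ordinary points $x_\fa$. For a character $\chi$ of $\Cl_n$ set
$$
\LL_v(f,\chi)=\sum_{\fa\in\Cl_n}\chi(\fa)\,G_{f,v}(x_\fa).
$$
This is a $v$-adic integer. Its square is a value of the anticyclotomic $p$-adic $L$-function of \cite{BDP}, at a point outside the range of interpolation.

\begin{thm}\label{thm:main}
Let $\mathcal B_n$ be the set of primes $p\nmid6N\ell$, split in $K$, such that $\LL_v(f,\chi)$ fails to be a unit for some place $v\mid p$ and some character $\chi$ of conductor $\ell^n$. The upper natural density of $\mathcal B_n$ tends to zero as $n\to\infty$.
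\end{thm}

The closest earlier result is due to Burungale \cite{Burungale}, building on work of Hida \cite{Hida} and Hsieh \cite{Hsieh}. It states, under a hypothesis on the residual representation, that for a \emph{fixed} place $v$ the number $\LL_v(f,\chi)$ is a unit for all but finitely many $\chi$ in the tower. The theorems of Howard \cite{Howard} and of Castella and Hsieh \cite{CH} also concern a fixed $p$. These are higher weight versions of Mazur's conjecture, which was proved in weight two by Cornut \cite{Cornut} and Vatsal \cite{Vatsal}. Since their exceptional sets depend on $p$, none of them produces a character which works for infinitely many primes.

Three recent preprints also concern a fixed period and a varying prime. They show that $p\nmid\tau(p)$ for a positive proportion of primes \cite{Ordinary}, that there are infinitely many non-Wolstenholme and non-Wieferich primes \cite{Wolstenholme}, and that more than a third of the primes are non-Wieferich \cite{Wieferich}. We do not use their results.

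\subsection{Selmer groups}
Let $V_{f,\chi,v}$ be the self-dual Tate twist of the $v$-adic Galois representation of $f$, restricted to $K$ and twisted by $\chi$. Its root number is $-1$. The generalized Heegner cycles of conductor $\ell^n$, which do not depend on $v$, define a class
$$
z_{f,\chi,v}\in H^1_f(K,V_{f,\chi,v})
$$
in the Bloch--Kato Selmer group \cite[\S4]{CH}. The following corollary assumes $N\ge5$ only because its references work with fine moduli spaces.

\begin{cor}\label{cor:selmer}
Suppose that $N\ge5$, and let $\varepsilon>0$. For every sufficiently large $n$ there is a set of primes $p$, of lower density at least $\frac12-\varepsilon$, with the following property. For every $v\mid p$ and every $\chi$ of conductor $\ell^n$, the class $z_{f,\chi,v}$ is non-zero and spans $H^1_f(K,V_{f,\chi,v})$. In particular,
$$
\dim H^1_f(K,V_{f,\chi,v})=1 .
$$
\end{cor}

One may take, for example, $f=\eta(\tau)^4\eta(5\tau)^4$, $K=\Q(\sqrt{-11})$ and $\ell=3$. We know of no earlier example of a non-CM form of weight at least four and a character $\chi$ for which this Selmer group was shown to have dimension one for infinitely many $p$.

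\begin{rem}
One expects the conclusion of the corollary at every prime as soon as $L'(f,\chi,\kappa)\neq0$. We fall short of this. Our argument says nothing about inert primes or characters of small conductor, and it does not determine the analytic rank.
\end{rem}

\subsection{Outline of the proof}
In characteristic zero, the integrals of $m$ independent cusp forms from a CM point are algebraically independent functions. Modulo $p$, and up to order $p$, they are all polynomials in a single function, with coefficients which are modular functions of degree $O(p)$. The constants of integration in these congruences are values of series such as (\ref{eqn:G}). If the constants vanish at many CM points, a zero estimate forces an auxiliary polynomial in the integrals to vanish modulo $p$. The same polynomial serves for all $p$ in a long interval, and the product formula bounds the number of such primes.

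The tools are classical. Auxiliary polynomials are reduced modulo many primes in the work of the Chudnovskys, Andr\'e and Bost (see \cite{Andre,Bost}). Wronskian zero estimates go back to Siegel and Shidlovskii, and resemble Stepanov's method in characteristic $p$. The passage in Section~\ref{sect:proof} from one character sum to many short relations follows Sinnott and Hida \cite{Hida}, and the separation of a ``geometric'' subgroup of $\Cl_n$ follows Cornut and Vatsal. The appendix adapts an argument of Edixhoven \cite{Edixhoven}.

\section{Definitions/Background}

Throughout, $k=2\kappa\ge4$, and $h$ denotes the absolute logarithmic Weil height.

\subsection{Modular curves}
Let $M\ge5$, and regard $Y_1(M)$ as a curve over $\Z[\frac1{6M}]$. Set $R(j)=j(j-1728)$ and let $U\subset Y_1(M)$ be the open subset where $R(j)$ is invertible. The geometric fibers of $U$ are irreducible, and $U$ is finite and \'etale over the corresponding open subset of the $j$-line. The derivation $\partial=d/dj$ therefore acts on $\Or(U)$. On $q$-expansions it is given by
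$$
\partial=(\D j)^{-1}\D,\qquad \D j=-E_4^2E_6/\Delta .
$$
The weight two form $\D j$ has no zeros on $U$. To a form $g$ of weight $k$ we attach the function
$$
\varphi_g=g/(\D j)^\kappa\in\Or(U).
$$

Let $\kk$ be an algebraically closed field in which $6M$ is invertible, and let $t\ge1$. On $U^t_\kk$ we have functions $j_1,\dots,j_t$ and derivations $\partial_1,\dots,\partial_t$. The \emph{degree} of an element of $\Or(U_\kk^t)$ is the largest order of its poles along the components of $X_1(M)^t\setminus U^t$. Degrees are subadditive under multiplication, and $\partial_i$ raises them by at most $3$. The completed local ring at a point $x$ is $\kk[[u]]=\kk[[u_1,\dots,u_t]]$, where $u_i=j_i-j_i(x)$. We write $\fm$ for its maximal ideal.

\subsection{Bol's operator}
In the coordinate $j$, Bol's operator in weight $-2$ takes the form
\begin{equation}\label{eqn:bol}
(\D j)^{-2}\,\D^3\,(\D j)^{-1}=\partial^3+2S\,\partial+(\partial S),\qquad
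S=\frac{j^2-1968j+2654208}{2R(j)^2}.
\end{equation}
Here $S$ is the Schwarzian derivative of $\tau$ with respect to $j$. The identity holds because both sides are monic in $\partial$ and annihilate $\tau^i\D j$ for $i=0,1,2$. It is an identity of differential operators over $\Z[\frac16](\!(q)\!)$, so it can be reduced modulo $p\ge5$.

Ramanujan's differential equations give
\begin{equation}\label{eqn:xi}
\xi:=\frac{\D^2j}{(\D j)^2}=-\frac{E_2E_4}{6jE_6}+\frac2{3j}+\frac1{2(j-1728)} .
\end{equation}
Let $\xi^*$ be the real analytic modular function obtained by replacing $E_2$ with $E_2^*=E_2-3/(\pi\operatorname{Im}\tau)$.

\subsection{Modular forms modulo $p$}\label{sect:modp}
Let $\kk=\overline\F_p$, where $p>k$ and $p\nmid M$. The Hasse invariant $A$ has weight $p-1$ and $q$-expansion $1$. The function
$$
H=A^{12}/\Delta^{p-1}\in\Or(U_\kk)
$$
has degree $O(p)$ and vanishes exactly at the supersingular points. Since $E_2\equiv E_{p+1}/A$, formula (\ref{eqn:xi}) defines a rational function $\xi$ on $U_\kk$, and $H\xi$ is regular of degree $O(p)$.

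The value of $E_2^*$ at a CM elliptic curve with an algebraic differential is algebraic. By a theorem of Katz \cite[\S8.0]{KatzEis}, it equals the value of the $p$-adic form $E_2$ at every place of good ordinary reduction. Thus, for a CM point $x\in U(\Qb)$ with reduction $\bar x$,
\begin{equation}\label{eqn:katz}
\xi^*(x)\in\Qb\qquad\text{and}\qquad \xi^*(x)\equiv\xi(\bar x)\pmod v
\end{equation}
at all ordinary places $v$ of sufficiently large residue characteristic.

The filtration $\operatorname{fil}(g)$ of a non-zero holomorphic form over $\kk$ is the least weight in which its $q$-expansion occurs. It is congruent to the weight modulo $p-1$. One has $\operatorname{fil}(\D g)\le\operatorname{fil}(g)+p+1$, with equality if $p\nmid\operatorname{fil}(g)$ \cite[Prop.~4.10]{Gross}.

\begin{lem}\label{lem:poles}
Let $g=\sum b_rq^r$ be a holomorphic form of weight $k$ over $\kk$, and set
$$
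g^{(i)}=\D^{p-1-i}g=\sum_{p\nmid r}b_rr^{-i}q^r .
$$
For $0\le i\le\kappa$, the series $g^{(i)}$ is the $q$-expansion of a holomorphic form of weight $k-2i+k(p-1)$.
\end{lem}

\begin{proof}
We may assume that $\D g\neq0$. Write $\operatorname{fil}(g^{(i)})=k-2i+e_i(p-1)$ for $-1\le i\le\kappa$. Since $g^{(-1)}=\D g$, we have $e_{-1}\le1$. Now let $i\ge0$. If $p\nmid\operatorname{fil}(g^{(i)})$, then $e_i=e_{i-1}-1$. Otherwise $e_i\equiv k-2i \pmod p$. The definition of $g^{(i)}$ gives $e_i\le p+1-i$, and this is less than $p+k-2i$ because $i\le\kappa<k-1$. So $e_i\le k-2i$ in the second case. By induction, $e_i\le k$ for all $i$.
\end{proof}

This is the only place where we need $k\ge4$. It follows that $g^{(i)}/(\D j)^{\kappa-i}$ is a rational function on $U_\kk$, whose product with $H^k$ is regular of degree $O(p)$. In particular
$$
\overline G_g:=g^{(\kappa)}
$$
is a function on the ordinary locus. For $g=f$ it is the reduction of $G_{f,v}$.

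\section{Primitives at CM points}

\subsection{Characteristic zero}
Let $\tau_0\in\HH$ be a CM point with image $x\in U(\Qb)$. Expand the function
$$
w_x=\frac{(\tau-\tau_0)(\tau-\bar\tau_0)}{\tau_0-\bar\tau_0}\,\frac{dj}{d\tau}
$$
as a power series in $u=j-j(x)$. It is annihilated by the operator (\ref{eqn:bol}), and differentiating twice gives
\begin{equation}\label{eqn:initial}
w_x(0)=0,\qquad \partial w_x(0)=1,\qquad \partial^2w_x(0)=\xi^*(x).
\end{equation}
Hence $w_x\in\Qb[[u]]$.

\begin{defn}
For a cusp form $g$ of weight $k$ on $\Gamma_1(M)$ with algebraic coefficients, set
$$
I_{g,x}=\int_0^u\varphi_g\,w_x^{\kappa-1}\,du\ \in\ \Qb[[u]].
$$
\end{defn}

Up to a non-zero constant, this is the integral $\int_{\tau_0}^\tau g\,Q\,d\tau$, where $Q$ is the polynomial $(\tau-\tau_0)^{\kappa-1}(\tau-\bar\tau_0)^{\kappa-1}$.

\begin{lem}\label{lem:indep}
If $g_1,\dots,g_m$ are linearly independent, then $I_{g_1,x},\dots,I_{g_m,x}$ are algebraically independent over $\C(j)$.
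\end{lem}

\begin{proof}
Let $V$ be the space of polynomials of degree at most $k-2$. The functionals $c_a(\gamma):P\mapsto\int_{\tau_0}^{\gamma\tau_0}g_aP\,d\tau$ are cocycles on $\Gamma_1(M)$ with values in $V^\vee$. Let $\mathcal G$ be the Zariski closure of the image of
$$
\Gamma_1(M)\longrightarrow (V^\vee)^m\rtimes\SL_2(\C),\qquad\gamma\mapsto(c_1(\gamma),\dots,c_m(\gamma),\gamma).
$$
It maps onto $\SL_2(\C)$, and the kernel is a subrepresentation of $(V^\vee)^m$. Suppose that the kernel is proper. Since $V$ is irreducible, some non-trivial combination $\sum\lambda_ac_a$ then extends to an algebraic cocycle of $\SL_2(\C)$, and is therefore a coboundary. This contradicts the injectivity of the Eichler--Shimura map. So $\mathcal G$ is the whole group.

For fixed $\tau$ we have
$$
\int_{\tau_0}^{\gamma\tau}g_aQ\,d\tau=c_a(\gamma)(Q)+\int_{\tau_0}^{\tau}g_a\cdot(Q|_{2-k}\gamma)\,d\tau .
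$$
The right-hand sides extend to a surjective morphism $\mathcal G\to\C^m$. A polynomial relation between $j$ and the integrals holds on all of $\HH$. Evaluating it at the points $\gamma\tau$ shows that it vanishes on $\{j(\tau)\}\times\C^m$. As $\tau$ is arbitrary, the relation is trivial.
\end{proof}

For a power series $F$ over $\Qb$, let $h_y(F)$ be the height of the projective point formed by $1$ and the coefficients of $F$ of order at most $y$.

\begin{lem}\label{lem:height}
There is a constant $C_g$, independent of $x$ and $y\ge1$, such that
$$
h_y(I_{g,x})\le C_g\,y\,\big(1+h(j(x))\big)+O_x(1).
$$
\end{lem}

\begin{proof}
Choose a basis of $\Or(U_{\Qb})$ over $\Qb[j,R^{-1}]$. This basis, and the vector $(w_x,\partial w_x,\partial^2w_x)$, each satisfy a system $\partial Y=BY$ over $\Qb[j,R^{-1}]$ which is independent of $x$. For a suitable constant $c$ we can write $\partial^iY/i!=R^{-ci}B_iY$, where $B_i$ is a polynomial matrix of degree $O(i)$. By Cauchy's estimates, the conjugates of the coefficients of $B_i$ have size $e^{O(i)}$.

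The first system has algebraic solutions. The second comes from the minimal equation of
$$
\D j=-j\,(1-1728/j)^{1/2}\,{}_2F_1\big(\tfrac1{12},\tfrac5{12};1;1728/j\big)^2,
$$
which is $j$ times a $G$-function of $1/j$. By the theorem of the Chudnovskys, both systems satisfy Galochkin's condition: the coefficients of $B_0,\dots,B_y$ have a common denominator of size $e^{O(y)}$ (see \cite[Ch.~IV, VI]{Andre} or \cite[Ch.~VII, VIII]{DGS}).

Evaluating at $j(x)$ gives the stated bound for $w_x$ and for the basis, and hence for $\varphi_g$. The initial values contribute the term $O_x(1)$. Finally, $h_y(FF')\le h_y(F)+h_y(F')+\log(y+1)$, and integration adds at most $\log\operatorname{lcm}(1,\dots,y)=O(y)$.
\end{proof}

\subsection{Characteristic $p$}
Keep the notation of \S\ref{sect:modp}. Let $w$ be an indeterminate, and extend $\partial$ to $\kk(U)[w]$ by
$$
\partial w=1+\xi w .
$$
Extend $\D$ to $\kk(\!(q)\!)[z]$ by $\D z=1$. By (\ref{eqn:xi}), the embedding of $\kk(U)[w]$ in $\kk(\!(q)\!)[z]$ which sends $w$ to $z\,\D j$ takes $\partial$ to $(\D j)^{-1}\D$. In particular, $w$ is annihilated by (\ref{eqn:bol}).

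\begin{lem}\label{lem:pcurv}
On $\kk(U)[w]$ we have $\partial^p=c\,\partial/\partial w$ for some non-zero $c\in\kk(U)$.
\end{lem}

\begin{proof}
The derivation $\D^p-\D$ kills $\kk(\!(q)\!)$ and sends $z$ to $-1$. Hochschild's formula $(a\partial)^p=a^p\partial^p+(a\partial)^{p-1}(a)\,\partial$, with $a=\D j$, gives $\D^p-\D=(\D j)^p\partial^p$. Thus $c=-(\D j)^{1-p}$, which is the $q$-expansion of $-A^2/(\D j)^{p-1}$.
\end{proof}

\begin{lem}[algebraic primitives]\label{lem:primitive}
Let $g$ be a holomorphic form of weight $k$ over $\kk$. There is a polynomial $\II_g\in\kk(U)[w]$, of degree at most $\kappa$ in $w$, such that
$$
\partial\II_g=\varphi_g\,w^{\kappa-1}\qquad\text{and}\qquad \II_g|_{w=0}=(-1)^{\kappa-1}(\kappa-1)!\,\overline G_g .
$$
The coefficients of $H^k\II_g$ are regular on $U_\kk$ and have degree $O(p)$, with a constant depending only on $k$ and $M$.
\end{lem}

\begin{proof}
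With $z=w/\D j$, set
$$
\II_g=\sum_{b=0}^{\kappa-1}(-1)^{\kappa-1-b}\,\frac{(\kappa-1)!}{b!}\,z^b\,g^{(\kappa-b)}+\frac{z^\kappa}{\kappa}\,\big(g-g^{(0)}\big).
$$
We have $\D g^{(i)}=g^{(i-1)}$ and $\D(g-g^{(0)})=0$. So the sum telescopes under $\D$, and $\D\II_g=z^{\kappa-1}g$. Dividing by $\D j$ gives the first formula. The assertion about the coefficients follows from Lemma~\ref{lem:poles}.
\end{proof}

\begin{lem}\label{lem:congruence}
Fix a CM point $x\in U(\Qb)$ and a cusp form $g$ with algebraic coefficients. Let $v$ be an ordinary place for $x$, of sufficiently large residue characteristic $p$. Then the coefficients of $w_x$ and $I_{g,x}$ of order less than $p$ are $v$-integral. Let $\bar w_x\in\kk[u]$ be the reduction of this part of $w_x$. Then $\partial\bar w_x\equiv1+\xi\bar w_x\pmod{u^{p-1}}$, and
$$
I_{g,x}\equiv\II_g|_{w=\bar w_x}-(-1)^{\kappa-1}(\kappa-1)!\,\overline G_g(\bar x)\pmod{(v,u^p)} .
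$$
\end{lem}

\begin{proof}
For $i\ge3$, the equation (\ref{eqn:bol}) expresses $i(i-1)(i-2)$ times the $i$th coefficient of a solution as a $v$-integral combination of the earlier ones. This proves integrality. It also shows that, over $\kk$, the equation modulo $u^{p-3}$ and three initial values determine a solution modulo $u^p$.

Let $\omega\in\kk[u]$ be the polynomial of degree less than $p$ with $\omega(0)=0$ and $\partial\omega\equiv1+\xi\omega\pmod{u^{p-1}}$. The substitution $w\mapsto\omega$ commutes with $\partial$ modulo $u^{p-1}$, so $\omega$ satisfies (\ref{eqn:bol}) modulo $u^{p-3}$. Its initial values are $0$, $1$ and $\xi(\bar x)$. By (\ref{eqn:katz}) and (\ref{eqn:initial}), we get $\omega=\bar w_x$. By Lemma~\ref{lem:primitive}, the two sides of the last congruence vanish at $u=0$ and have the same derivative modulo $u^{p-1}$.
\end{proof}

\section{A zero estimate}

The following estimate will be used both in characteristic zero and in characteristic $p$. Let $\kk$ be algebraically closed with $6M\in\kk^\times$. Let $\E$ be a free $\Or(U^t_\kk)$-module of rank $r$ with a chosen basis. The degree of an element of $\E$ is the largest degree of its coordinates.

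Suppose that $\partial_1,\dots,\partial_t$ act on $\E\otimes\kk(U^t)$ and satisfy the Leibniz rule. Suppose also that, for some non-zero $H_i\in\Or(U^t_\kk)$, the operators $\delta_i=H_i\partial_i$ preserve $\E$ and raise degrees by at most $D'$. Let $\Phi\in\E$ be non-zero of degree at most $D$. Let $\CC$ be the smallest $\kk(U^t)$-subspace which contains $\Phi$ and is stable under the $\partial_i$.

\begin{prop}\label{prop:zero}
Let $\Sigma\subset U^t(\kk)$ be finite, and let $y\ge2r+2t$ be an integer. Suppose that for each $x\in\Sigma$ there is an $\Or(U^t_\kk)$-linear map $\mathrm{ev}_x$ from $\E$ to the completed local ring $\kk[[u]]$ at $x$ such that:
\begin{enumerate}
\item $\mathrm{ev}_x(\delta\Phi)\in\fm^{y-r}$ for every word $\delta$ of length less than $r$ in the $\delta_i$;
\item $\mathrm{ev}_x(\CC\cap\E)$ contains a unit.
\end{enumerate}
Then $j(\Sigma)\subset\A^t$ lies on a hypersurface of degree at most $C\,r(D+rD')/y$, where $C$ depends only on $M$ and $t$.
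\end{prop}

\begin{proof}
The spans of the $\delta\Phi$, over words of length at most $i$, increase strictly with $i$ until they reach $\CC$. So $\CC$ has a basis $\Phi_1,\dots,\Phi_{r'}$ of such elements, with words of length less than $r$. Let $W$ be a non-zero maximal minor of their coordinate matrix. It has degree at most $r(D+rD')$. By Cramer's rule, $W\cdot(\CC\cap\E)$ is contained in the $\Or(U_\kk^t)$-span of the $\Phi_i$. Conditions (1) and (2) now show that $W$ vanishes to order at least $y-r$ at every $x\in\Sigma$.

The norm of $W$ to $\kk[j_i,R(j_i)^{-1}]$ is non-zero and is divisible by $W$. After clearing its denominator, we obtain a non-zero polynomial in $j_1,\dots,j_t$ of degree $O(r(D+rD'))$. It vanishes to order at least $y-r$ on $j(\Sigma)$, because $j$ is \'etale.

Let $I$ be the homogeneous ideal of the finite set $j(\Sigma)\subset\mathbb P^t$. Hochster and Huneke \cite{HH} proved that, in every characteristic, the symbolic power $I^{(ti)}$ is contained in $I^i$. Take $i=\lfloor(y-r)/t\rfloor\ge y/(2t)$. The homogenization of our polynomial lies in $I^i$, so $I$ contains a non-zero form whose degree is at least $i$ times smaller.
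\end{proof}

\section{Relations between values of primitives}

Fix $t\ge1$ and set $m=t(2t+4)+1$. Let $g_{a,i}$, for $1\le a\le m$ and $1\le i\le t$, be cusp forms of weight $k$ on $\Gamma_1(M)$ with algebraic coefficients. Assume that $g_{1,1},\dots,g_{m,1}$ are linearly independent.

Let $\Sigma\subset U^t(\Qb)$ be a finite set of tuples $x=(x_1,\dots,x_t)$ of CM points. Let $F$ be a number field over which the forms, the points and the numbers $\xi^*(x_i)$ are defined.

\begin{defn}
A finite place $v$ of $F$ is \emph{exceptional} if all the points $x_i$ have ordinary reduction at $v$, and
$$
\sum_{i=1}^t\overline G_{g_{a,i}}(\bar x_i)=0\qquad\text{for all }x\in\Sigma\text{ and }1\le a\le m .
$$
We disregard the finitely many places at which these reductions are not defined. Let $\mu(p)$ be the sum of $[F_v:\Q_p]/[F:\Q]$ over the exceptional places $v\mid p$.
\end{defn}

The number $\mu(p)$ lies in $[0,1]$, and does not change when $F$ is enlarged.

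\begin{thm}\label{thm:relations}
There is a constant $C$, depending only on $M$ and the forms $g_{a,i}$, with the following property. Let $L\ge C$ be an integer. Suppose that $h(j(x_i))\le L$ for all $x\in\Sigma$ and all $i$, and that $j(\Sigma)$ lies on no hypersurface of degree at most $L^{m+3t+1}$. Then
$$
\limsup_{X\to\infty}\ \frac1X\sum_{p\le X}\mu(p)\log p\ \le\ \frac CL .
$$
\end{thm}

The proof occupies the rest of this section. Implied constants depend only on $M$ and the forms. We take $X$ large in terms of $L$, $\Sigma$ and $F$, and set $y=\lceil X/L^3\rceil$.

\subsection{The auxiliary polynomial}
For $x\in\Sigma$ set
$$
J_{a,x}=\sum_{i=1}^tI_{g_{a,i},x_i}(u_i)\ \in\ F[[u_1,\dots,u_t]].
$$
The series $J_{1,x},\dots,J_{m,x}$ are algebraically independent over $\C(j_1,\dots,j_t)$. To see this, give $u_2,\dots,u_t$ arbitrary small complex values and apply Lemma~\ref{lem:indep}.

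By linear algebra, there is a subset $\Sigma'\subset\Sigma$ with at most
$$
\binom{L^{2t+4}+t}{t}\le2^tL^{m-1}
$$
elements such that $j(\Sigma')$ lies on no hypersurface of degree at most $L^{2t+4}$. This is the non-vanishing of a determinant, so it remains true modulo all but finitely many places.

Consider polynomials $P(j_1,\dots,j_t,J_1,\dots,J_m)$ over $F$, of degree less than $y$ in each $j_i$ and less than $L$ in each $J_a$. Write $P_x\in F[[u]]$ for the result of substituting $J_a=J_{a,x}$. A coefficient of $P_x$ of order less than $y$ is a linear form in the coefficients of $P$. Lemma~\ref{lem:height} gives $h_y(J_{a,x})\ll Ly$, and each monomial contains fewer than $mL$ factors $J_a$. The powers of the $j_i$ contribute $O(Ly)$. So each of these linear forms has height $O(L^2y)$, even when $1$ is adjoined to its coefficients.

There are $y^tL^m$ unknowns, and the conditions
\begin{equation}\label{eqn:vanish}
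P_x\in\fm^y\qquad\text{for all }x\in\Sigma'
\end{equation}
amount to at most $2^tL^{m-1}y^t$ equations. This is at most half the number of unknowns if $L\ge2^{t+1}$. Siegel's lemma over $F$ \cite[\S2.9]{BG} provides a non-zero solution $P$ of projective height
\begin{equation}\label{eqn:hP}
h(P)\ll L^2y .
\end{equation}
The terms which depend on $F$ are absorbed because $y$ is large.

\subsection{A non-zero coefficient}

\begin{lem}\label{lem:nonzero}
If $L$ is large, then $P_x\notin\fm^y$ for some $x\in\Sigma$.
\end{lem}

\begin{proof}
Form the polynomial ring over $\Or(U^t_{\Qb})$ in variables $w_i,w_i',w_i''$ of weight one and $J_a$ of weight $\kappa$. Let $\partial_i$ send $w_i$ to $w_i'$, send $w_i'$ to $w_i''$, and act on $w_i''$ as dictated by (\ref{eqn:bol}). Let it kill the $w$-variables with other indices, and set $\partial_iJ_a=\varphi_{g_{a,i}}w_i^{\kappa-1}$.

The polynomials of weight at most $\kappa mL$ form a free module $\E$ of rank $r\ll L^{m+3t}$. It is stable under the operators $\delta_i=\partial_i$, with $D'\ll1$. It contains $\Phi=P$, which has degree $D\ll y$. Substituting the series $w_{x_i}$, their derivatives and the $J_{a,x}$ gives maps $\mathrm{ev}_x$ which commute with the $\partial_i$.

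By algebraic independence, $P_x\ne0$, so some derivative of $P_x$ is a unit. This is condition (2) of Proposition~\ref{prop:zero}. If $P_x\in\fm^y$ for all $x\in\Sigma$, then (1) holds as well. In that case $j(\Sigma)$ lies on a hypersurface of degree $O(r(y+r)/y)=O(L^{m+3t})$, contrary to hypothesis.
\end{proof}

\subsection{Divisibility}

\begin{lem}\label{lem:divisible}
Suppose that $L$ is large. Let $v$ be an exceptional place above a prime $p$ with $y<p\le X$. Scale $P$ so that it is $v$-integral with non-zero reduction $\bar P$. Then $P_x\equiv0\pmod{(v,\fm^y)}$ for every $x\in\Sigma$.
\end{lem}

\begin{proof}
Let $\kk=\overline\F_p$. Let $\E$ be the module of polynomials over $\Or(U^t_\kk)$ in $w_1,\dots,w_t$, of degree at most $\kappa mL$ in each variable. Its rank is $r\ll L^t$. Let $H_i$ and $\xi_i$ be the pull-backs of $H$ and $\xi$ from the $i$th factor. Set $\partial_iw_i=1+\xi_iw_i$, and let $\partial_i$ kill the other variables. The operators $\delta_i=H_i\partial_i$ preserve $\E$, with $D'\ll p$.

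Let $\JJ_a$ be the sum over $i$ of the polynomials $\II_{g_{a,i}}(w_i)$, each pulled back from the $i$th factor. By Lemma~\ref{lem:primitive},
$$
\Phi=(H_1\cdots H_t)^{kmL}\,\bar P(j_1,\dots,j_t,\JJ_1,\dots,\JJ_m)
$$
belongs to $\E$ and has degree $D\ll y+Lp\ll Lp$.

For $x\in\Sigma$, define $\mathrm{ev}_x$ by $w_i\mapsto\bar w_{x_i}(u_i)$. By Lemma~\ref{lem:congruence}, it commutes with the $\delta_i$ modulo $\fm^{p-1}$. Since $v$ is exceptional, the constants in that lemma cancel when we sum over $i$. Hence $\mathrm{ev}_x(\JJ_a)\equiv J_{a,x}$, and
\begin{equation}\label{eqn:ev}
\mathrm{ev}_x(\Phi)\equiv(H_1\cdots H_t)^{kmL}\,P_x\pmod{(v,\fm^p)} .
\end{equation}
The $H_i$ are units at $\bar x$, so it suffices to prove that $\Phi=0$.

Suppose not, and apply Proposition~\ref{prop:zero} to the reduction of $\Sigma'$. Condition (1) follows from (\ref{eqn:vanish}) and (\ref{eqn:ev}), since $y\le p-1$. The space $\CC$ is stable under $\partial_i^p$, and hence under $\partial/\partial w_i$ by Lemma~\ref{lem:pcurv}. The degrees of $\Phi$ in the $w_i$ are less than $p$, so some iterated derivative of $\Phi$ with respect to the $w_i$ is a non-zero element of $\kk(U^t)$. Thus $1\in\CC$, which gives (2).

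The reduction of $j(\Sigma')$ therefore lies on a hypersurface of degree
$$
\ll r(D+rD')/y\ll L^{2t}p/y\le L^{2t+3}.
$$
For large $L$ this contradicts the choice of $\Sigma'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relations}}
By Lemma~\ref{lem:nonzero}, some $P_x$ has a non-zero coefficient $\beta\in F$ of order less than $y$. It is the value at $P$ of a linear form of height $O(L^2y)$. Primes $p>y$ are unramified in $F$. So Lemma~\ref{lem:divisible} says that $|\beta|_v\le|p|_v\,\|P\|_v$ at each exceptional place with $y<p\le X$. Estimate $\beta$ trivially at all other places. The product formula and (\ref{eqn:hP}) give
$$
\sum_{y<p\le X}\mu(p)\log p\le h(P)+O(L^2y)\ll L^2y\ll X/L .
$$
The primes $p\le y$ contribute $O(y)$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

We return to the notation of \S\ref{sect:statement}. Set $h_1=|\Cl_1|$. The kernel of $\Cl_n\to\Cl_1$ is cyclic of order $\ell^{n-1}$. For $n\ge2$, a character $\chi$ of conductor $\ell^n$ is faithful on this kernel, so $\ker\chi$ is killed by $h_1$.

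\subsection{From one character sum to many relations}
Let $d_0$ be a common multiple of the residue degrees of the field $K_f(\mu_{h_1\ell})$. Then $p^{d_0}\equiv1\pmod{h_1\ell}$ for all $p\nmid h_1\ell$. Fix $\nu\ge1$, and call a prime $p\nmid h_1\ell$ \emph{admissible} if $p^{d_0}\not\equiv1\pmod{\ell^{\nu+1}}$. By Dirichlet's theorem, the density of the remaining primes tends to zero as $\nu\to\infty$. It therefore suffices to show, for fixed $\nu$, that the upper density of the admissible primes in $\mathcal B_n$ tends to zero.

Set $e=2h_1^2\ell^\nu$, and let $B\subset\Cl_n$ be the subgroup killed by $e$. Its order is at most $h_1e$. From now on, ``bounded'' means bounded independently of $n$.

\begin{lem}\label{lem:frobenius}
Let $p>k$ be admissible and split in $K$, with $p\nmid N$. Let $v\mid p$, and suppose that $\LL_v(f,\chi)$ is not a unit, where $\chi$ has conductor $\ell^n$. Set $\psi=\chi|_B$. Then
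\begin{equation}\label{eqn:relation}
\sum_{\fb\in B}\psi(\fb)\,\overline G_f(\bar x_{\fa\fb})=0\qquad\text{for all }\fa\in\Cl_n
\end{equation}
in the residue field of $v$. The same holds at every place with the same restriction to $F_1=KK_f(\mu_e)$.
\end{lem}

\begin{proof}
Raise the equation $\sum\chi(\fa)\overline G_f(\bar x_\fa)=0$ to the power $p^{d_0}$. This fixes the coefficients of $\overline G_f$, and permutes the points $\bar x_\fa$ by a translation of $\Cl_n$. So the equation still holds when $\chi$ is replaced by its $p^{d_0}$th power.

As $p$ is admissible, the closure of the group generated by $p^{d_0}$ in $\Z_\ell^\times$ contains $1+\ell^\nu\Z_\ell$. The equation therefore holds for $\chi\chi_1^i$ for every $i$, where $\chi_1=\chi^{h_1\ell^\nu}$. By Fourier inversion, the sum of $\chi(\fa)\overline G_f(\bar x_\fa)$ over each coset of $\ker\chi_1$ vanishes. This kernel is killed by $e$, so each coset of $B$ is a union of such cosets. This proves (\ref{eqn:relation}). An automorphism of $\Qb$ over $F_1$ fixes $f$ and $\psi$ and translates the points $x_\fa$, which gives the last assertion.
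\end{proof}

\subsection{The geometric subgroup}
Let $\ell^s$ be the exact power of $\ell$ dividing $e$, and let $n$ be large. For $d\mid D_K$, let $\fd$ be the ideal of $\Or_n$ of norm $d$. For $b\in\Z$, let $\fc_b$ be the invertible fractional ideal which equals $\Or_n$ away from $\ell$, and is generated at $\ell$ by
$$
1+b\,\ell^{n-s}\sqrt{-D_K}.
$$
The map $b\mapsto\fc_b$ identifies $\Z/\ell^s\Z$ with the kernel of $\Cl_n\to\Cl_{n-s}$. The classes $\fc_b\fd^{-1}$ form a subgroup $B_0$ of $B$, isomorphic to the product of this kernel with the group of order two for each prime factor of $D_K$.

\begin{lem}\label{lem:far}
A class in $B\setminus B_0$ contains no integral ideal of norm less than $\ell^{n/e}$.
\end{lem}

\begin{proof}
Let $\fb$ be an invertible integral ideal of norm less than $\ell^{n/e}$ whose class is in $B$. We may assume that it is not divisible by an integer greater than $1$. The ideal $\fb^e$ has a generator in $\Or_n$ of norm less than $\ell^n$. Elements of $\Or_n\setminus\Z$ have norm at least $\ell^{2n}$, so this generator is in $\Z$. It follows that $\fb$ agrees with some $\fd$ away from $\ell$.

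At $\ell$, the ideal $\fb$ has a generator $\alpha+\beta\ell^n\sqrt{-D_K}$, where $\alpha,\beta\in\Z_\ell$ are not both divisible by $\ell$. If $\alpha$ is a unit, so is the generator. Otherwise $\beta$ is a unit, and the bound on the norm shows that the valuation $s'$ of $\alpha$ is less than $n/2$. Up to a scalar, the generator is then $1+\beta'\ell^{n-s'}\sqrt{-D_K}$ with $\beta'$ a unit. This element has order $\ell^{s'}$ modulo $\Q_\ell^\times(\Or_n\otimes\Z_\ell)^\times$, and its $e$th power is trivial there. So $s'\le s$, and the class of $\fb$ lies in $B_0$.
\end{proof}

Let $\fb_1,\dots,\fb_t$ represent the cosets of $B_0$ in $B$. The number $t$ is bounded. Set $m=t(2t+4)+1$. Fix a prime $\lambda\nmid N\ell$ which splits in $K$, let $\fq$ be a prime of $\Or_n$ above it, and set
$$
M=ND_K\lambda^m\ell^{2s}.
$$

\begin{lem}\label{lem:basis}
For each $\fa\in\Cl_n$ there are $\tau_\fa\in\HH$, with $j(\tau_\fa)=j(\fa)$, and an integer $\rho_\fa$ prime to $\ell$, with the following property. For $1\le a\le m$, $b\in\Z$ and $d\mid D_K$, the Heegner point attached to $\fa\,\fq^{-a}\fc_b\fd^{-1}$ is the image in $Y_0(N)$ of
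$$
d\lambda^a\big(\tau_\fa+\rho_\fa b/\ell^s\big).
$$
\end{lem}

\begin{proof}
Let $e_1$ generate $\fa$ at $\ell$, and put $e_2=\ell^n\sqrt{-D_K}\,e_1$. Then $e_1,e_2$ is a basis of $\fa\otimes\Z_\ell$, and $e_1+(b/\ell^s)e_2,\ e_2$ is a basis of $\fa\fc_b\otimes\Z_\ell$. Let $\fN'$ be the product of $\fN$, $\fq^m$ and the ideal of norm $D_K$. The group $\fN'^{-1}\fa/\fa$ is cyclic of order $N'=ND_K\lambda^m$.

The map $\SL_2(\Z)\to\SL_2(\Z/M\Z)$ is surjective. So $\fa$ has an oriented basis $\omega_1,\omega_2$ such that $\omega_2/N'$ generates $\fN'^{-1}\fa/\fa$, and
$$
\omega_1\equiv\rho_\fa e_1,\qquad\omega_2\equiv e_2\pmod{\ell^{2s}}
$$
for some unit $\rho_\fa$. Comparing the lattices at each prime shows that $\fa\,\fq^{-a}\fc_b\fd^{-1}$ has the basis $\omega_1+(\rho_\fa b/\ell^s)\omega_2,\ \omega_2/(d\lambda^a)$. Its level structure is generated by $\omega_2/(Nd\lambda^a)$. Take $\tau_\fa=\omega_1/\omega_2$.
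\end{proof}

Let $\psi$ be the restriction to $B$ of a character of conductor $\ell^n$. For $\rho\in(\Z/\ell^s\Z)^\times$ and $1\le a\le m$, define
$$
g_a^{\rho}(\tau)=\sum_{d\mid D_K}\ \sum_{b\bmod\ell^s}\psi(\fc_b\fd^{-1})\,(d\lambda^a)^\kappa f\big(d\lambda^a(\tau+\rho b/\ell^s)\big).
$$
This is a cusp form of weight $k$ on $\Gamma_1(M)$. The factor $(d\lambda^a)^\kappa$ cancels when the $r$th coefficient is divided by $r^\kappa$. So Lemma~\ref{lem:basis} and the $q$-expansion principle give, for $p\nmid M$,
\begin{equation}\label{eqn:B0}
\overline G_{g_a^{\rho_\fa}}(\tau_\fa)=\sum_{\fb\in B_0}\psi(\fb)\,\overline G_f(\bar x_{\fa\fq^{-a}\fb}),
\end{equation}
where $\tau_\fa$ stands for the reduction of its image in $Y_1(M)$.

\begin{lem}\label{lem:forms}
For each $\rho$, the forms $g_1^\rho,\dots,g_m^\rho$ are linearly independent.
\end{lem}

\begin{proof}
The root of unity $\psi(\fc_1)$ has order exactly $\ell^s$. The sum over $b$ therefore selects the Fourier coefficients whose index lies in one invertible class $r_0$ modulo $\ell^s$. The form $g_a^\rho$ is supported on multiples of $\lambda^a$. If $r$ is prime to $\lambda D_K$ and $\lambda^ar\equiv r_0$, its coefficient of index $\lambda^ar$ is a non-zero multiple of $a_r$. By triangularity, it suffices to show that every invertible class modulo $\ell^s$ contains an $r$ prime to $\lambda D_K$ with $a_r\neq0$.

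If some class did not, we would get a linear relation between the twists of $f$ by the characters modulo $\ell^s$, with their Euler factors at $\lambda D_K$ removed. Since $\ell\nmid N$, these twists have distinct systems of Hecke eigenvalues, and so there is no such relation.
\end{proof}

\subsection{End of the proof}
By the pigeonhole principle, there are classes $\rho_1,\dots,\rho_t$ modulo $\ell^s$ and a subset $\Omega\subset\Cl_n$, of proportion at least $\ell^{-st}$, such that $\rho_{\fa\fb_i}\equiv\rho_i$ for all $\fa\in\Omega$. Set
$$
g_{a,i}=g_a^{\rho_i},\qquad\Sigma=\{(\tau_{\fa\fb_1},\dots,\tau_{\fa\fb_t}):\fa\in\Omega\}\subset U^t(\Qb).
$$
As $n$ and $\psi$ vary, only finitely many levels $M$ and families $(g_{a,i})$ occur. The constant of Theorem~\ref{thm:relations} is therefore bounded.

Take $L=n^2$. Each $j(\fa)$ is conjugate to $j(\Or_n)$, and $\C/\Or_n$ has an isogeny of degree $\ell^n$ to $\C/\Or_K$. Faltings's isogeny inequality and the comparison of $h(j)$ with the Faltings height \cite{Silverman} give $h(j(\fa))\ll n$. By Lemma~\ref{lem:far} and Proposition~\ref{prop:AO}, a hypersurface containing $j(\Sigma)$ has degree $\gg\ell^{cn}/n$ for a constant $c>0$. Together with Lemma~\ref{lem:forms}, this verifies the hypotheses of Theorem~\ref{thm:relations} for large $n$.

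Apply (\ref{eqn:relation}) to the classes $\fa\fq^{-a}$, and split $B$ into cosets of $B_0$. By (\ref{eqn:B0}), we get
$$
\sum_{i=1}^t\psi(\fb_i)\,\overline G_{g_{a,i}}(\tau_{\fa\fb_i})=0\qquad\text{for all }\fa\in\Omega\text{ and }1\le a\le m .
$$
We absorb the roots of unity $\psi(\fb_i)$ into the forms $g_{a,i}$, which still range over a finite set. Then every place at which (\ref{eqn:relation}) holds is exceptional.

Let $p\in\mathcal B_n$ be admissible and large. By Lemma~\ref{lem:frobenius}, we have $\mu(p)\ge1/[F_1:\Q]$ for at least one of the boundedly many characters $\psi$. By Theorem~\ref{thm:relations} and the prime number theorem, these primes have upper density $O(n^{-2})$. This tends to zero, as required. \qed

\subsection{Proof of Corollary~\ref{cor:selmer}}
Choose $n$ so large that $\mathcal B_n$ has upper density at most $\varepsilon$. Let $p\notin\mathcal B_n$ be split in $K$ and prime to $6\ell(k-1)!\,N\phi(N)$, where $\phi$ is Euler's function. Both $\ell^n$ and $D_K$ are odd, so the $p$-adic Gross--Zagier formula \cite[Thms.~5.9 and 5.13]{BDP} applies. It expresses $\LL_v(f,\chi)$ as a scalar multiple of the Bloch--Kato logarithm at $v$ of the $\chi$-component of the generalized Heegner cycle, evaluated on the class of $f$. Conventions may replace $\chi$ by $\chi^{-1}$, which has the same conductor. Since all the numbers $\LL_v(f,\chi)$ are units, all the classes $z_{f,\chi,v}$ are non-zero.

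Castella and Hsieh \cite[Thm.~B]{CH} prove that if the root number is $-1$ and $z_{f,\chi,v}\ne0$, then $z_{f,\chi,v}$ spans the Selmer group. Their hypotheses are that $p\nmid2(k-1)!\,N\phi(N)$, that $p$ and the prime factors of $N$ split in $K$, and that the conductor of $\chi$ is prime to $N$. They do not require $f$ to be ordinary at $p$. These hypotheses all hold here. \qed

\appendix

\section{Degrees of Galois orbits}

We need a form of the Andr\'e--Oort conjecture for our orbits in which the dependence on the degree is polynomial. Since $K$ is fixed, Edixhoven's method provides it unconditionally.

For a prime $\lambda$, let $T_\lambda$ be the correspondence on $\A^t=Y(1)^t$ given by an isogeny of degree $\lambda$ in each coordinate. We use the following case of \cite[Thm.~4.1]{Edixhoven}. Let $Z\subset\A^t$ be closed of pure dimension $d$, and suppose that each of its components contains a special point. Let $\lambda>3$ exceed the degrees of the projections of these components to the coordinate spaces $\A^d$. If $Z\subset T_\lambda Z$, then every component of $Z$ is special.

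\begin{prop}\label{prop:AO}
Let $\fb_1,\dots,\fb_t\in\Cl_n$ and $\Theta\le|\Cl_n|$. Suppose that no class $\fb_i\fb_{i'}^{-1}$ with $i\ne i'$ contains an integral ideal of norm less than $\Theta$. Let $\Omega\subset\Cl_n$ have proportion at least $\delta>0$. Then any hypersurface containing the points
$$
\mathbf j(\fa)=\big(j(\fa\fb_1),\dots,j(\fa\fb_t)\big),\qquad\fa\in\Omega,
$$
has degree $\gg\Theta^c/n$, where $c=(t+2)^{-t}$. The implied constant depends only on $K$, $\ell$, $t$ and $\delta$.
\end{prop}

\begin{proof}
Let the hypersurface have degree $\Lambda$. We may assume that it is defined over $\Qb$. The greedy algorithm covers $\Cl_n$ by $O(\log|\Cl_n|)=O(n)$ translates of $\Omega$. Translations are induced by the Galois group of $K$, so some non-zero polynomial of degree $O(n\Lambda)$ vanishes on the whole orbit. The space of such polynomials is defined over $K$. Hence a point $x$ of the orbit lies on a $K$-irreducible hypersurface of degree $O(n\Lambda)$.

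Let $Z\subsetneq\A^t$ be any $K$-irreducible variety through $x$. Write $\deg Z$ for the sum of the degrees of its geometric components, each of which contains a conjugate of $x$. If $\dim Z=0$, then $\deg Z\ge|\Cl_n|\ge\Theta$. Otherwise, choose a prime $\lambda\nmid6\ell$, split in $K$, with $\deg Z<\lambda\ll\deg Z$. A Frobenius element at $\lambda$ moves each coordinate of $x$ by an isogeny of degree $\lambda$, so $x\in T_\lambda Z$.

Suppose that $Z\subset T_\lambda Z$. Then the components of $Z$ are proper special subvarieties. If a coordinate is constant on one of them, it has at least $|\Cl_n|$ conjugates. If not, one of them projects onto a modular curve $Y_0(A)\subset\A^2$. This curve has degree at least $A$, and $A\ge\Theta$ by hypothesis. In both cases $\deg Z\ge\Theta$.

Suppose instead that $Z\not\subset T_\lambda Z$. Replace $Z$ by a $K$-irreducible component of $Z\cap T_\lambda Z$ through $x$, which has smaller dimension. The modular polynomial of level $\lambda$ has degree $2\lambda$. By B\'ezout's inequality, the new variety has degree at most $(2\lambda)^t(\deg Z)^2\ll(\deg Z)^{t+2}$.

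After fewer than $t$ replacements we reach a variety of degree at least $\Theta$. Therefore $\Theta\ll(n\Lambda)^{(t+2)^t}$.
\end{proof}

\end{document}
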